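\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\p{\partial}
\def\f{\frac}
\def\dl{\delta}
\def\vt{\vartheta}
\def\ls{\lesssim}
\def\bu{\mathbf u}
\def\bX{\mathbf X}
\def\bR{\mathbb R}
\def\bC{\mathbb C}
\def\sH{\mathsf H}
\def\cL{\mathcal L}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cH{\mathcal H}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cX{\mathcal X}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\dv{\operatorname{div}}

\begin{document}
\title{\normalsize\bf GENERIC FINITE-TIME BLOW-UP FOR THE 3D PRANDTL BOUNDARY LAYER EQUATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
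\maketitle

\begin{abstract}
We prove that for the three dimensional Prandtl equations with zero outflow, an open and dense set of tangentially analytic data has no global Gevrey-2 solution. No symmetry is imposed, and the data may be arbitrarily small. The obstruction is a stable square-root singularity of the velocity.
\end{abstract}

\section{Introduction}

This paper concerns the Prandtl equations with zero outflow in $\{t>0,\ (x,y)\in\bR^2,\ z>0\}$. With $\bu=(u,v)$ and $\nabla=(\p_x,\p_y)$, they are
\begin{equation}\label{P}
\left\{\begin{aligned}
&\p_t\bu+\bu\cdot\nabla\bu+w\p_z\bu=\p_z^2\bu,\qquad w=-\int_0^z\dv\bu\,d\bar z,\\
&\bu|_{z=0}=0,\qquad \lim_{z\to\infty}\bu=0,\qquad \bu|_{t=0}=\bu_0 .
\end{aligned}\right.
\end{equation}

In two dimensions, monotone data have a well developed theory, for which we refer to \cite{OS,XZ}. Without monotonicity, the linearized problem is ill-posed in Sobolev spaces \cite{GD}, and local solutions exist for analytic \cite{SC,LCS} and Gevrey-2 \cite{DG} data. For analytic data of size $\varepsilon$, Ignatova and Vicol \cite{IV} reached the time $\exp(\varepsilon^{-1}/\log\varepsilon^{-1})$. Global existence for small data with zero vertical mean is the subject of \cite{PZ,WWZ}.

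Singularities were computed by van Dommelen and Shen \cite{VS}. The blow-up theorems of E and Engquist \cite{EE}, Kukavica, Vicol and Wang \cite{KVW}, and Collot, Ghoul, Ibrahim and Masmoudi \cite{CGIM} treat large data that vanish on a vertical line. They rely on the closed equation satisfied by $\p_xu$ on that line, which a general perturbation destroys. For the inviscid equation, generic singularities are described in \cite{CGM}.

In three dimensions, Li, Masmoudi and Yang \cite{LMY} proved local well-posedness in Gevrey-2. Small analytic solutions are almost global \cite{LZ}; see \cite{PX1} for the axially symmetric case. Pan and Xu \cite{PX} showed that Gevrey-2 data of size $\varepsilon$ have lifespan at least $c_M\varepsilon^{-M}$ for every $M$, and left global existence open. We show that it fails, and that it fails generically.

\begin{definition}
For $0\le k\le3$, let $\sH^k$ consist of the functions with $\p_z^jf\in L^2(\bR_+,e^{z^2/4}dz)$ for $j\le k$, and $\p_z^jf(0)=0$ for even $j<k$. Write $\p_h^\alpha=\p_x^{\alpha_1}\p_y^{\alpha_2}$. The space $\cX^\sigma_r$ of real data has the norm
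\[
\|\bu_0\|^2_{\cX^\sigma_r}=\sum_{j\ge0}\f{r^{2j}}{(j!)^{2\sigma}}\sup_{|\alpha|=j}\|\p_h^\alpha\bu_0\|^2_{L^2(\bR^2;\sH^3)} .
\]
A \emph{solution} on a set $\cO$ of points $(t,x,y)$ is a continuous $\bu$ that satisfies the equations and boundary conditions of \eqref{P} on $\cO\times\bR_+$ and, on each compact subset of $\cO$, a bound
\[
\|(1+z)\p_h^\alpha\bu(t,x,y,\cdot)\|_{H^3(\bR_+)}\le C^{|\alpha|+1}(|\alpha|!)^2 .
\]
The \emph{lifespan} $T^*(\bu_0)$ is the supremum of those $t_1$ for which there is a solution on $[0,t_1]\times\bR^2$ with datum $\bu_0$.
\end{definition}

The data of \cite{PX} are those of $\cX^2_r$. Our class of solutions contains theirs, and allows the Gevrey radius to be arbitrarily small.

\begin{theorem}\label{main}
Let $r>0$.
\begin{itemize}
\item[(i)] The set $\{\bu_0:T^*(\bu_0)<\infty\}$ contains an open and dense subset of $\cX^1_r$.
\item[(ii)] For small $\varepsilon$, the ball $\{\|\bu_0\|_{\cX^1_r}<\varepsilon\}$ contains a nonempty open set on which
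\[
T^*(\bu_0)\le\exp(C_r\,\varepsilon^{-1}\log\varepsilon^{-1}).
\]
\item[(iii)] The data of finite lifespan are dense in $\cX^\sigma_r$ for each $\sigma\in[1,2]$.
\end{itemize}
\end{theorem}

We comment on the scope of this result.
\begin{itemize}
\item Global data are nowhere dense in $\cX^1_r$. Thus no global solution, not even $\bu=0$, remains global under all small analytic perturbations.
\item The obstruction is a blow-up of $\p_x\bu$ (Theorem \ref{detail}). It is produced by a condition on a bounded part of the datum, and density follows by placing that part far away. We do not claim that the singularity we exhibit is the first one.
\item Openness is proved in the analytic topology only.
\end{itemize}

\section{Notations and a detailed form of the main theorem}

\subsection{Notations}

We write $a\ls b$ for $a\le Cb$, and $a\simeq b$ if also $b\ls a$. The letter $c_0$ denotes small positive constants. From Section \ref{s3} to Section \ref{s7} we use the self-similar variables underlying \cite{IV}: put $s=\log(1+t)$, and rename $z/\sqrt{1+t}$ and $(1+t)\bu$ as $z$ and $\bu$. Then
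\begin{equation}\label{SS}
\bu_s+B(\bu,\bu)=\cL\bu,\qquad \cL=\p_z^2+\f z2\p_z+1,\qquad B(f,g)=f\cdot\nabla g-g_z\int_0^z\dv f .
\end{equation}
The operator $\cL$ is conjugate to a harmonic oscillator. It is self-adjoint and nonpositive on $\sH^0$, the domain of $(1-\cL)^{k/2}$ is $\sH^k$, and $z\p_z:\sH^2\to\sH^0$ is bounded. Its kernel is spanned by
\[
U(z)=\sqrt{e/2}\;ze^{-z^2/4},\qquad \max U=U(\sqrt2)=1,\qquad U''(\sqrt2)=-1 .
\]
Let $\sH^k_{\vt_0}$ be the space of $f$ for which $\vt\mapsto f(e^\vt\cdot)$ is a bounded holomorphic map from $\{|\vt|<\vt_0\}$ to $\sH^k$. This dilation turns $\cL$ into $\cL_\vt=e^{-2\vt}\p_z^2+\f z2\p_z+1$.

\subsection{Detailed form of the main theorem}

We say that a solution on $\cO$ is \emph{determined by} $\bu_0$ if every solution on a slab $[0,t_1]\times\bR^2$ with datum $\bu_0$ agrees with it on $\cO\cap\{t\le t_1\}$. Note that elements of $\cX^1_r$ extend holomorphically to the tube $\{|\im x|+|\im y|<r\}$.

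\begin{theorem}\label{detail}
Let $r>0$. For every large integer $L$ there are $\mathbf a_L\in\cX^1_r$ of norm at most $C_rL^{-1}\log L$, a compact subset $\mathcal K_L$ of the tube, and $\varepsilon_L>0$ with the following property. Suppose that $\bu_0\in\cX_r^1$ and
\begin{equation}\label{trap}
\sup_{\mathcal K_L}\|\bu_0-\mathbf a_L\|_{\sH^3}<\varepsilon_L .
\end{equation}
Then $\bu_0$ determines a bounded solution on an open set containing a segment $\{t_*\}\times(x_*,x_*+d)\times\{0\}$, where $t_*=e^L-1$. For some constants $c_*,n_*$,
\begin{equation}\label{sing}
c_*-\max_{z>0}(u-n_*v)(t_*,x,0,z)\simeq\sqrt{x-x_*}\qquad\text{as }x\downarrow x_* .
\end{equation}
In particular $T^*(\bu_0)\le t_*$.
\end{theorem}

The last assertion follows from \eqref{sing}: for a solution on $[0,t_*]\times\bR^2$, the left side would be Lipschitz in $x$.

\medskip\noindent{\bf Proof of Theorem \ref{main} from Theorem \ref{detail}.}
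Condition \eqref{trap} is open in $\cX_r^1$, and (ii) follows by taking $L\simeq\varepsilon^{-1}\log\varepsilon^{-1}$. Let $\mathcal U$ be the open set of data having a tangential translate that satisfies \eqref{trap} for some $L$. All these data have finite lifespan. Any $\bu_0\in\cX^1_r$ is square integrable on smaller tubes. Hence its supremum on $\mathcal K_L+(N,0)$ tends to $0$ as $N\to\infty$, by the mean value property. Thus $\bu_0+\mathbf a_L(x-N,y,z)\in\mathcal U$ for large $N$. As $\|\mathbf a_L\|\to0$, this proves (i). Finally, $\cX^1_r$ embeds continuously in $\cX^\sigma_r$, and densely by Fourier truncation. This gives (iii). \qed

\section{Three propositions: proof of Theorem \ref{detail}}\label{s3}

We first construct a singular front that travels on the shear flow $U$, slightly faster than every fluid particle ahead of it. Only its exponentially small tail influences the singularity at time $s=L$. The singular part can therefore be removed from the datum, and a rescaling makes what remains small. Finally we show that the singularity survives three dimensional perturbations, using the distance to the front as the evolution variable.

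\subsection{The singular front}

Let $c=1+\dl>1$ and $X=x-cs$. The field $(F(X,z),0)$ solves \eqref{SS} if
\begin{equation}\label{TW}
(F-c)F_X-F_z\int_0^zF_X=\cL F .
\end{equation}
Where $F<c$, introduce the von Mises variables $\tau=X_0-X$, $\psi=\int_0^z(c-F)$ and $q=(c-F)^2$. With primes denoting $\p_\psi$, \eqref{TW} becomes
\begin{equation}\label{VM}
q_\tau=\sqrt q\,q''+\f z2q'+2\sqrt q-2c,\qquad z=\int_0^\psi q^{-1/2},\qquad q|_{\psi=0}=q|_{\psi=\infty}=c^2 .
\end{equation}

\begin{proposition}[The front]\label{front}
There are $\dl,\kappa,\vt_0>0$ and real $\phi_n\in\sH^3$, with $\|\phi_n\|_{\sH^2_{\vt_0}}\le C^n$, such that
\[
F=U+\sum_{n\ge1}e^{-n\kappa X}\phi_n
\]
solves \eqref{TW} for large $\re X$. For large $X_0$, the corresponding solution $\bar q$ of \eqref{VM} has a finite maximal interval $[0,\tau_*)$. There are $\psi_*,\nu>0$ such that, with
\[
\mu=\tau_*-\tau,\qquad\varrho=\big(\mu+\tanh^2(\psi-\psi_*)\big)^{1/2},
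\]
we have $\bar q''\ge c_0$ near $(\tau_*,\psi_*)$, and
\begin{equation}\label{ref}
\bar q\simeq\varrho^2,\qquad|\bar q-c^2|\ls e^{-2\nu\psi^2},\qquad|\p_\psi^j\bar q|\le C_j\varrho^{2-j}e^{-2\nu\psi^2}\quad(j\ge1).
\end{equation}
\end{proposition}

This is a singularity of Moore--Rott--Sears type, known formally for flows over moving walls; see \cite{ESC}. Outside Section \ref{s4}, the front is fixed and constants may depend on it.

\subsection{Approach to the front and stability of its singularity}

For $0<\gamma\le\min(\dl/2,1/20)$ and $K\ge1$, let $\square=[-1,1]+i[-1,1]$. We define boxes in the variable $\bX=(X,y)\in\bC^2$:
\[
\Omega_L=(X_0+\square)\times K\square,\qquad\Sigma=([\dl,c]+\gamma\square)\times\gamma\square,\qquad\Omega_s=\Omega_L+(L-s)\Sigma .
\]
Put $\Omega^+=\Omega_0+\square\times\square$ and $\mathcal Q=\{s\in\bC:|s-L|<K\}\times\operatorname{int}\Omega_L$.

\begin{proposition}[Long-time estimate]\label{long}
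There is $C_1$ such that for each $\gamma$ one can choose a large $X_0$ and a small $\vt_1>0$ with the following property. Let $K\ge1$, and let the integer $L$ be large depending on $\gamma,K$. Let the real datum $\bu_0$ be holomorphic near $\Omega^+$ with values in $\sH^3$, and
\begin{equation}\label{close}
\sup_{\Omega^+}\|\bu_0-(F,0)\|_{\sH^1}\le e^{-C_1L/\gamma}.
\end{equation}
Then $\bu_0$ determines a solution on the real points of $\mathcal Q$. It is holomorphic on $\mathcal Q$, and $\sup_{\mathcal Q}\|\bu-(F,0)\|_{\sH^1_{\vt_1}}\le e^{-L}$.
\end{proposition}

\begin{proposition}[Stability of the singularity]\label{stab}
Given a large $X_0$ and a small $\vt_1$, there are $K$ and $\varepsilon_0>0$, independent of $L>K$, with the following property. If a datum determines a solution that is holomorphic on $\mathcal Q$ and satisfies $\sup_{\mathcal Q}\|\bu-(F,0)\|_{\sH^1_{\vt_1}}\le\varepsilon_0$, then it determines a bounded solution satisfying \eqref{sing}.
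\end{proposition}

\subsection{Completion of the proof of Theorem \ref{detail}}

We use entire cut-off functions. Let $\mathcal E(\xi)=\pi^{-1/2}\int_{-\infty}^\xi e^{-t^2}dt$. The quantity $e^{-\re\xi^2}$ bounds $|\mathcal E|$ for $\re\xi\le0$, and bounds $|1-\mathcal E|$ for $\re\xi\ge0$. Moreover,
\[
\re\sinh^2\omega\ge\tfrac18e^{2|\re\omega|}-\tfrac12\qquad\text{for }|\im\omega|\le\tfrac12 .
\]
On $\Omega^+$ we have $\re X\ge\dl L/2$. So there is $N_0\le C/\gamma$ such that the terms $n>N_0$ of $F$ sum to $O(e^{-2C_1L/\gamma})$ there. Set
\begin{gather*}
J(X)=\mathcal E\big(\sqrt{\kappa\dl L/4}\,\sinh\omega\big),\qquad\omega=\f{X-\dl L/4}{20\gamma L},\\
\Theta(\xi)=\mathcal E\big(\sinh(\log L+\xi/L)\big)\,\mathcal E\big(\sinh(\log L-\xi/L)\big),\\
\tilde a=\Theta(X)\Theta(y)\Big(U+J(X)\sum_{n\le N_0}e^{-n\kappa X}\phi_n\Big).
\end{gather*}
Consider the strips $|\im X|,|\im y|\le10\gamma L$. If $\gamma$ is small, the following bounds hold for large $L$.
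\begin{itemize}
\item On $\Omega^+$ we have $\re\omega\ge\dl/(80\gamma)$, so $|1-J|\le e^{-2C_1L/\gamma}$. Also $|1-\Theta|\le e^{-c_0L^2}$ there.
\item If $\re X\ge\dl L/8$, then $|J|\le2e^{3\kappa\dl L/32}$, so $|Je^{-n\kappa X}|\le1$.
\item If $\re X\le\dl L/8$, then $\re\omega\le-\dl/(160\gamma)$ and $-n\kappa\re X\le CL|\re\omega|$ for $n\le N_0$, with $C$ independent of $\gamma$. Again $|Je^{-n\kappa X}|\le1$.
\end{itemize}
Fix such a $\gamma$. Then take $X_0,\vt_1$ from Proposition \ref{long}, and $K,\varepsilon_0$ from Proposition \ref{stab}. For large $L$, every datum close enough to $(\tilde a,0)$ on $\Omega^+$ satisfies \eqref{close}, and the two propositions give \eqref{sing}.

System \eqref{P} is invariant under $\bu\mapsto\Lambda^{-1}\bu(t,\Lambda x,\Lambda y,z)$. With $\Lambda=5\gamma L/r$, put
\[
\mathbf a_L=\Lambda^{-1}(\tilde a(\Lambda x,\Lambda y,z),0),\qquad\mathcal K_L=\Lambda^{-1}\Omega^+ .
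\]
The set $\mathcal K_L$ lies in the tube. On horizontal lines of the strip, $\|\Theta\|_{L^2}^2\ls L\log L$. Hence $\mathbf a_L$ has $L^2(\bR^2;\sH^3)$ norm at most $C_rL^{-1}\log L$ on each plane with $|\im x|,|\im y|\le2r$. Cauchy's inequalities give the same bound in $\cX^1_r$. \qed

\subsection{A preliminary lemma}

The following domain of dependence property is proved in the Appendix. It is stated in the variables of \eqref{P}.

\begin{lemma}\label{uniq}
Let $\bu^1,\bu^2$ be solutions on a relatively open set $\cO\subset[0,t_1]\times\bR^2$ that agree on $\cO\cap\{t=0\}$. Let $\Phi(t,x,y)$ be locally Lipschitz, with $\Phi_t+\bu^2\cdot\nabla\Phi\ge0$ almost everywhere on $\cO\times\bR_+$. Suppose that the points of $\{\Phi<a\}$ over which $\bu^1\not\equiv\bu^2$ lie in a compact subset of $\cO$. Then $\bu^1=\bu^2$ over $\{\Phi<a\}$.
\end{lemma}

\section{Construction of the singular front}\label{s4}

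In this section we prove Proposition \ref{front}, taking $\dl$ small.

We use the classical parabolic theory \cite{Li} for \eqref{VM} as follows. The part $\psi/(2c)$ of the drift can be removed by a dilation and the rest is of lower order, so positive solutions exist locally. While $q>0$, the maximum principle gives $|q-c^2|\le Ce^{C\tau}$. Thus $z\ge\psi/C$ on bounded intervals, and $e^{C\tau-c_0\psi^2}$ is a barrier for $q-c^2$. In a frame following a curve $\dot\psi_0=-z(\tau,\psi_0)/2$, the drift is the local quantity $\f12\int_{\psi_0}^\psi q^{-1/2}$. Hence the Krylov--Safonov and Schauder estimates bound all $\psi$-derivatives wherever $q$ lies between positive constants, whatever $q$ does elsewhere. By interpolation these derivatives have Gaussian decay. In particular, the solution continues as long as $\inf q>0$.

\subsection{The rescaled equation and its unstable mode}

Let $\psi_c=\int_0^{\sqrt2}(c-U)$, and set $q=\dl^2Q$, $X=-\dl^2T$, $\psi=\psi_c+\dl^{3/2}\Psi$. In the rest of this section primes on functions of $\Psi$ denote $\p_\Psi$, and $\|\cdot\|$ is the supremum norm. Then
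\begin{equation}\label{Q}
Q_T=\sqrt Q\,Q''+\tfrac12\sqrt\dl\,zQ'+2\dl\sqrt Q-2c,\qquad z=\sqrt\dl\int^\Psi Q^{-1/2},
\end{equation}
where the integral starts at the wall. The shear flow gives an equilibrium $(Q_\dl,z_\dl)$, with
\[
\sqrt{Q_\dl}=\dl^{-1}(c-U(z_\dl))\ge1,\qquad\sqrt\dl\,Q_\dl'=-2U_z(z_\dl),\qquad\sqrt{Q_\dl}\,Q_\dl''=-2U_{zz}(z_\dl).
\]
It is monotone on each side of $0$. As $\dl\to0$, it converges locally smoothly to
\[
Q_0=(1+\zeta^2/2)^2,\qquad\text{where }\Psi=\zeta+\zeta^3/6 .
\]
The difference $R=Q-Q_\dl$ solves
\begin{equation}\label{R}
R_T=\sqrt Q\,R''+\tfrac12\sqrt\dl\,zR'+\f{Q_\dl''+2\dl}{\sqrt Q+\sqrt{Q_\dl}}R-U_z(z_\dl)(z-z_\dl).
\end{equation}
Since $\int^\Psi Q_\dl^{-3/2}=\dl^{3/2}\int_0^{z_\dl}(c-U)^{-2}\le C(1+z_\dl)$, we have, uniformly in $\dl$,
\begin{equation}\label{z}
|z-z_\dl|\le C\sqrt\dl\,(1+z_\dl)\|R\|\,(1+\|R\|/\min Q)^{1/2}.
\end{equation}
The coefficients grow at most linearly, so the maximum principle applies to bounded functions. It gives
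\begin{equation}\label{Rb}
\tfrac d{dT}\|R\|\le C\|R\|+C\sqrt\dl\,\|R\|^{3/2}(\min Q)^{-1/2}.
\end{equation}

The linearization of \eqref{R} is
\[
\cA_\dl=\sqrt{Q_\dl}\,\p_\Psi^2+\tfrac12\sqrt\dl\,z_\dl\p_\Psi+V_\dl+N_\dl,
\]
where $V_\dl-1/Q_0\to0$ uniformly, and the nonlocal part $N_\dl$ has norm $O(\sqrt\dl)$ on $L^\infty$. For the limit $\cA_0=\p_\zeta Q_0^{-1/2}\p_\zeta+1/Q_0$, direct computation gives
\[
\cA_0\zeta=0,\qquad\cA_0\varphi_0=\tfrac12\varphi_0,\qquad\varphi_0=e^{-\zeta^2/4}.
\]
This is the real-exponent counterpart of the instability in \cite{CHT,GD}, for which explicit formulas appear in \cite{DK}.

\begin{lemma}\label{mode}
For small $\dl$, the Dirichlet operator $\cA_\dl$ on $L^\infty$ has a real eigenvalue $\kappa_\dl\to1/2$, with uniformly bounded eigenfunctions $\varphi_\dl$ converging locally to $\varphi_0$. It has no real eigenvalue above $4/5$.
\end{lemma}

\begin{proof}
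We have $1/Q_0\le\f23(1+\varphi_0)$, that is, $\cA_0(\varphi_0+\f14)\le\f23(\varphi_0+\f14)$. Cutting off $\varphi_0$ far away gives a weight $\omega_1\simeq1$, constant outside a compact set, with $\cA_0\omega_1\le\f7{10}\omega_1$. For small $\dl$, the maximum principle bounds the growth rate in the norm $\|\cdot/\omega_1\|$ by $4/5$. This proves the last assertion.

Next let $\omega_2=\min(|\zeta|,2)+c_0(1-\zeta^2)_+^3$. We have $\cA_0(1-\zeta^2)^3<0$ near $0$, and $1/Q_0\le1/9$ for $|\zeta|\ge2$. So for small $c_0$, $\cA_0\omega_2\le\f14\omega_2$ on $\{\Psi\ne0\}$; the corners at $|\zeta|=2$ have the favorable sign. For $\kappa'\in[\f25,\f35]$ and small $\dl\ge0$, the maximum principle with this weight and a Neumann series for $N_\dl$ give a unique bounded solution of
\[
\cA_\dl\varphi=\kappa'\varphi\quad(\Psi\ne0),\qquad\varphi(0)=1,
\]
vanishing at the wall if $\dl>0$. It is uniformly bounded. By compactness and uniqueness, the jump $\varphi'(0+)-\varphi'(0-)$ is continuous in $\kappa'$ and converges as $\dl\to0$. For $\dl=0$ we have $(\kappa'-\cA_0)(\varphi-\varphi_0)=(\f12-\kappa')\varphi_0$. By Hopf's lemma the jump then has the strict sign of $\f12-\kappa'$. Hence, for small $\dl$, it vanishes at some $\kappa_\dl\to\f12$.
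\end{proof}

\subsection{The series for $F$}

Here $\dl$ is fixed and $\kappa=\kappa_\dl/\dl^2$. The series in Proposition \ref{front} solves \eqref{TW} if
\begin{equation}\label{rec}
(n\kappa\cB-\cL)\phi_n=\kappa\sum_{i+j=n}j\Big(\phi_i\phi_j-\p_z\phi_i\int_0^z\phi_j\Big),\qquad\cB\phi=(c-U)\phi+U_z\int_0^z\phi .
\end{equation}
The operator $\cB$ is invertible on $L^\infty$, $\sH^0$ and $\sH^2$, with $\cB^{-1}f=\p_z\big((c-U)\int_0^z(c-U)^{-2}f\big)$. A variation $\phi$ of $F$ at fixed $z$ corresponds to the variation $-2\cB\phi$ of $q$ at fixed $\psi$. Thus $\phi_1=\f12\dl^2\cB^{-1}\varphi_\dl$ is a bounded solution of \eqref{rec} for $n=1$. It satisfies $(\kappa c-\cL)\phi_1\in\sH^0$ with $\kappa c>1$. Bounded solutions of this last equation are unique, so $\phi_1\in\sH^2$.

For $n\ge2$, the operator $n\kappa\cB-\cL:\sH^2\to\sH^0$ is Fredholm of index zero, and injective by Lemma \ref{mode}. Moreover
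\[
n\|\phi\|_{\sH^0}+\|\phi\|_{\sH^2}\le C\|(n\kappa\cB-\cL)\phi\|_{\sH^0}\qquad(n\ge2).
\]
For large $n$ this is the energy estimate for $\cB\phi$, since $\cL\cB^{-1}-(c-U)^{-1}\cL$ is bounded from $\sH^1$ to $\sH^0$. The left sides $a_n$ for $\phi=\phi_n$ therefore satisfy $a_n\le C\sum_{i+j=n}a_ia_j$, whence $a_n\le C^n$. By \eqref{rec}, $\cL\phi_n\in\sH^1$, so $\phi_n\in\sH^3$.

Replacing $\cL,U$ by $\cL_\vt,U(e^\vt\cdot)$ is a holomorphic perturbation that is small in these norms, uniformly in $n$. So the bound in $\sH^2_{\vt_0}$ follows once $\phi_1\in\sH^2_{\vt_0}$. To see this, fix $\phi^*$ outside the range of $\kappa\cB-\cL$, and solve
\[
(\kappa\cB_\vt-\cL_\vt)\phi=b\phi^*,\qquad\p_z\phi(0)=e^\vt\p_z\phi_1(0)
\]
for $(\phi,b)\in\sH^2\times\bC$. At $\vt=0$ this problem is invertible, because an element of the kernel is determined by its slope at $0$. Its solution is therefore holomorphic in $\vt$, and equals $(\phi_1(e^\vt\cdot),0)$ for small $\vt\ge0$.

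\subsection{The limit $\dl\to0$}

In the next two lemmas, constants are independent of $\dl$.

\begin{lemma}\label{anc}
There is $T_0$ such that the solution $R$ given by $F$ satisfies $\|R+e^{\kappa_\dl T}\varphi_\dl\|\le Ce^{2\kappa_\dl T}$ for $T\le T_0$.
\end{lemma}

\begin{proof}
With $b=\f12\sqrt\dl z_\dl$ we have $\sqrt{Q_\dl}\varphi_\dl''+b\varphi_\dl'=O(1)$. On $\{z_\dl\le2\}$, interpolation bounds $\varphi_\dl'$. At a maximum of $|b\varphi_\dl'|$ in $\{z_\dl>2\}$, the equation reads $(1-2z_\dl^{-2})b\varphi_\dl'=O(1)$. Since $b\varphi_\dl'\to0$ at infinity, we get
\[
|\varphi_\dl''|+\sqrt\dl(1+z_\dl)|\varphi_\dl'|\le C .
\]
Let $S=R+e^{\kappa_\dl T}\varphi_\dl$. While $\|R\|$ is small, \eqref{R} and \eqref{z} give
\[
S_T-\sqrt Q\,S''-\tfrac12\sqrt\dl\,zS'-V_\dl S-N_\dl S=O\big((\|S\|+e^{\kappa_\dl T})^2\big),
\]
and the weight $\omega_1$ still yields the growth rate $4/5$. For fixed $\dl$, the series gives $S=O(e^{2\kappa_\dl T})$ as $T\to-\infty$. Hence
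\[
\|S(T)\|\le C\int_{-\infty}^Te^{\f45(T-T')}\big(\|S(T')\|+e^{\kappa_\dl T'}\big)^2dT' .
\]
Since $2\kappa_\dl>9/10$, a continuity argument concludes the proof.
\end{proof}

Along a sequence $\dl\to0$, the solutions converge locally smoothly to a solution of
\begin{equation}\label{lim}
Q_T=\sqrt Q\,Q''-2,\qquad\|Q-Q_0+e^{T/2}\varphi_0\|\le Ce^T\quad(T\le T_0).
\end{equation}
Let $(-\infty,T_*)$ be its maximal interval as a positive solution with $Q-Q_0$ bounded at each time. Interior estimates on cylinders of width $Q_0^{1/4}$ show that $Q_T$ is bounded in $\Psi$, and tends to $0$ uniformly as $T\to-\infty$. So the maximum principle gives uniqueness in this class. Together with \eqref{Rb}, this extends the convergence to all $T<T_*$.

\begin{lemma}\label{quench}
We have $T_*<\infty$ and $\min Q\to0$ as $T\to T_*$. For each large $\Psi_1$, there are $n_0,n_1>0$ such that $n_0\le Q''\le n_1$ on $[T_0,T_*)\times[-\Psi_1,\Psi_1]$.
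\end{lemma}

\begin{proof}
For $a>0$, the difference $d=Q(T+a)-Q(T)$ satisfies $d\le Ce^T$ for $T\ll0$. It solves a linear equation for which $\omega_1e^{4T/5}$ is a supersolution when $T\ll0$. Comparison from $T=-\infty$ gives $d\le0$. The function $P=\f12\sqrt Q\,Q''=1+\f12Q_T$ therefore satisfies $P\le1$. It tends to $1$ as $T\to-\infty$, and
\[
P_T=\sqrt Q\,P''-P(1-P)/Q .
\]
By the strong maximum principle, $0<P<1$.

Next we use Kaplan's method \cite{Ka}. By the convexity of $Q^{-1/2}$,
\[
2\p_T(\sqrt{Q_0}-\sqrt Q)\ge(Q_0-Q)''+Q_0^{-3/2}(Q_0-Q).
\]
Testing with $\varphi_0$ shows that $I=\int(\sqrt{Q_0}-\sqrt Q)\varphi_0\,d\Psi>0$ satisfies $\dot I\ge I/4$. As $I$ is bounded, $T_*<\infty$. By \eqref{Rb}, $Q-Q_0$ stays bounded up to $T_*$, so $\min Q\to0$.

For large $\Psi_1$, the solution is smooth and positive near $\Psi=\pm\Psi_1$ up to $T=T_*$, and $0<P<1$ there. Thus $2\alpha\le P\le1-2\alpha$ on the parabolic boundary of the rectangle, for some $\alpha>0$. The upper bound propagates inside, so $Q_T\le-4\alpha$ and $Q\ge4\alpha(T_*-T)$. Now $P$ is a subsolution and $Q^\alpha$ is a supersolution for $\p_T-\sqrt Q\p_\Psi^2+2\alpha/Q$. Hence $P\le CQ^\alpha$. Finally, $n=Q''$ solves
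\begin{equation}\label{n}
n_T=\sqrt Q\,n''+2(\sqrt Q)'n'+\Big(\f PQ-\f{Q'^2}{4Q^{3/2}}\Big)n .
\end{equation}
Since $P/Q\ls(T_*-T)^{\alpha-1}$ is integrable, $n\le n_1$. Convexity then gives $Q'^2\le2n_1Q$. So the last coefficient in \eqref{n} is at least $-C(T_*-T)^{-1/2}$, and $n\ge n_0$.
\end{proof}

\subsection{Proof of Proposition \ref{front}}

By \eqref{Rb} there is $C_0$ such that, for each $T_1<T_*$, we have $\|R\|\le C_0$ up to time $T_1$ once $\dl$ is small. Choose $\Psi_1$ with $Q_0\ge C_0+3$ for $|\Psi|\ge\Psi_1-2$. Take $T_1$ close to $T_*$, and then $\dl$ small in our sequence. For the solution of \eqref{Q}, the minimum $m=\min Q$ at time $T_1$ is then as small as we wish, and $n_0/2\le n\le2n_1$ on $[-\Psi_1,\Psi_1]$. We continue the solution as long as
\begin{equation}\label{boot}
m>0,\qquad\|R\|\le C_0+1,\qquad n_0/4\le n\le4n_1\ \text{ on }[-\Psi_1,\Psi_1].
\end{equation}
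At the minimum, \eqref{Q} gives $-3\le\dot m\le-1$. So the remaining time is at most $m(T_1)$, and $\int m^{-1/2}dT\le2\sqrt{m(T_1)}$.

By \eqref{Rb}, $\|R\|$ barely increases. The frames that follow the drift near $\pm\Psi_1$ barely move, since $z\ls m^{-1/2}$ there. By the interior estimates in these frames, $n(T,\pm\Psi_1)$ barely changes. Inside we have $Q'^2\ls Q$, and differentiating \eqref{Q} twice gives
\[
n_T-\sqrt Q\,n''-\big(2(\sqrt Q)'+\tfrac12\sqrt\dl z\big)n'=O(m^{-1/2}).
\]
The last two bounds in \eqref{boot} therefore improve. They persist until $m$ reaches zero, which it does at a linear rate.

Now fix $\dl$. We prove by induction that $|\p_\Psi^jQ|\ls Q^{1-j/2}$ on $[-\Psi_1,\Psi_1]$; this is known for $j\le2$. For $j\ge3$ put $Y=Q^{j/2-1}\p_\Psi^jQ$. Differentiating \eqref{Q} and using the lower order bounds, we find
\[
Y_T-\sqrt Q\,Y''-\big(\tfrac12\sqrt\dl z+O(1)\big)Y'+\f{(j-2)c}QY=O(Q^{-1/2})(1+|Y|).
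\]
The boundary values are bounded and $m^{-1/2}$ is integrable, so $Y$ is bounded.

The minimum point moves with speed $|Q_T'|/n\ls m^{-1/2}$. Hence it converges, and stays within $O(\sqrt m)$ of its limit. This limit defines $\psi_*$, and \eqref{boot} gives $\bar q\simeq\varrho^2$. Outside $[-\Psi_1,\Psi_1]$, the estimates \eqref{ref} follow from the remarks opening this section. \qed

\section{Long-time estimates near the front}

In this section we prove Proposition \ref{long}. Let $I_s(\xi)=\sup_{\Omega_s}\re(\xi\cdot\bX)$ for $\xi\in\bC^2$, and define $I_\Sigma$ likewise. We seek $f=\bu-(F,0)$ in the form
\[
f(s,\bX,z)=\int_{\bC^2}e^{\xi\cdot\bX-I_s(\xi)}\hat f(s,\xi,z)\,d\xi ,
\]
and solve the equation at the level of the amplitudes $\hat f$. On a unit time interval we use
\begin{align*}
\|f\|_{\mathsf E}&=\int\Big(\|\hat f\|_{L^\infty\sH^1\cap L^2\sH^2}+\langle\xi\rangle^{1/2}\|\hat f\|_{L^\infty\sH^0}+\langle\xi\rangle\|\hat f\|_{L^2\sH^0}\Big)d\xi,\\
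\|G\|_{\mathsf F}&=\int\|\hat G\|_{L^2\sH^0}d\xi,\qquad\|f(s)\|_{\mathsf T}=\int\big(\|\hat f(s)\|_{\sH^1}+\langle\xi\rangle^{1/2}\|\hat f(s)\|_{\sH^0}\big)d\xi .
\end{align*}
Products correspond to convolutions and $I_s$ is subadditive, so
\begin{equation}\label{bil}
\|B(f,g)\|_{\mathsf F}\le C\|f\|_{\mathsf E}\|g\|_{\mathsf E}.
\end{equation}

\subsection{The linear estimate}

Let $\mathbf e=(1,0)$. In the moving frame, the linearization at $U\mathbf e$ is
\begin{equation}\label{lin}
\hat f_s+d\hat f-U_z\mathbf e\int_0^z\xi\cdot\hat f-\cL\hat f=\hat G,\qquad d=I_\Sigma(\xi)-(c-U)\xi_1 .
\end{equation}
Since $\dl\le c-U\le c$, the definition of $\Sigma$ gives $\re d\ge\gamma|\xi|$.

\begin{lemma}\label{l5}
On $[k,k+1]$, solutions of \eqref{lin} satisfy $\|f\|_{\mathsf E}\le e^{C/\gamma}(\|f(k)\|_{\mathsf T}+\|G\|_{\mathsf F})$.
\end{lemma}

\begin{proof}
First let $k=0$ and $G=0$; norms are those of $\sH^0$. We use the auxiliary function of \cite{DG,LMY}. Put $\cP=\p_s+d-\p_z^2-\f z2\p_z$, and solve $\cP\cH=\int_0^z\xi\cdot\hat f$ with zero initial and wall values. Set $g=\hat f-U_z\cH\mathbf e$. Using $\cL U=0$, we find
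\[
\cP g=g+\big(2U_{zz}\cH_z-\tfrac12U_z\cH\big)\mathbf e,\qquad\cP\cH_z=\tfrac12\cH_z+\xi\cdot g,\qquad g|_{z=0}=\cH_{zz}|_{z=0}=0 .
\]
Also $\sup_z|\cH|\ls\|\cH_z\|$. The energy estimate for $\|g\|^2+\langle\xi\rangle^{-1}\|\cH_z\|^2$, followed by Duhamel's formula for $\cH_z$, gives for $s\le1$
\[
\|\hat f(s)\|\le C(1+|\xi|s)e^{(C\langle\xi\rangle^{1/2}-\gamma|\xi|)s}\|\hat f(0)\|\le e^{C/\gamma}e^{-\gamma|\xi|s/2}\|\hat f(0)\| .
\]
For general $G$, Duhamel's formula and Young's inequality now bound the two terms of the $\mathsf E$ norm that contain $\langle\xi\rangle$. Maximal regularity for $\p_s-\cL$ bounds the remaining one.
\end{proof}

\subsection{Proof of Proposition \ref{long}}

\noindent{\bf Representation of the data.}
Apply Cauchy's formula on the two rectangles of $\Omega^+$. On a side with outer normal $n\in\{\pm1,\pm i\}$, write
\[
(X'-X)^{-1}=\bar n\int_0^\infty e^{-t\bar n(X'-X)}dt,\qquad\re\bar n(X'-X)\ge1\ \text{ on }\Omega_0,
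\]
and do the same in $y$. This represents $f(0)$ by a measure in $\xi$. Convolving it with a radial probability density supported in $|\xi|\le1/L$ leaves the function unchanged, and changes the weights by a bounded factor. Hence $\|f(0)\|_{\mathsf T}\le CL^2e^{-C_1L/\gamma}$. The same smoothing, applied to the series for $F$, gives $\|F-U\|_{\mathsf E}\le Ce^{-\kappa X_0}$.

\medskip\noindent{\bf Existence.}
To gain analyticity in $s$ and $z$ we use Angenent's parameter trick \cite{An}. The function $\bu(e^{\vt'}s,\bX,e^{\vt s/L}z)$ should solve
\[
\bu_s=\f\vt Lz\bu_z+e^{\vt'}\big(c\bu_X-B(\bu,\bu)+\cL_{\vt s/L}\bu\big).
\]
One solution is $F(X,e^{\vt s/L}z)\mathbf e$. The difference $f$ solves \eqref{lin}, where $G$ is the sum of $-e^{\vt'}B(f,f)$ and a linear term of norm $O(|\vt|+|\vt'|+e^{-\kappa X_0})$ from $\mathsf E$ to $\mathsf F$.

Take $X_0$ large and $\vt_1$ small, depending on $\gamma$, and let $|\vt|,|\vt'|<\vt_1$ be complex. By Lemma \ref{l5} and \eqref{bil}, the contraction principle solves the problem on a unit interval for small data, multiplying the $\mathsf T$ norm by at most $e^{C/\gamma}$. If $C_1$ is large, we can repeat this $L$ times. We obtain a solution, holomorphic in $(\vt,\vt')$, with
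\[
\sup_{0\le s\le L}\sup_{\Omega_s}\|f(s)\|_{\sH^1}\le e^{-L}.
\]

\noindent{\bf Identification.}
For real $\vt,\vt'$, undo the change of variables. This gives a real solution of \eqref{SS} with datum $\bu_0$ on $\{0\le s\le e^{\vt'}L,\ \Phi<0\}$, where
\[
\Phi=\max_{n=(\pm1,0),(0,\pm1)}\big(n\cdot\bX-I_{e^{-\vt'}s}(n)\big).
\]
Its $H^3$ regularity in $z$ follows from $\bu_0\in\sH^3$ by two applications of maximal regularity for the heat equation, since $B(\bu,\bu)$ vanishes at the wall and costs one $z$-derivative.

Our choices ensure that $e^{\vt'}(c-u,-v)\in\Sigma$, so $\Phi$ is nondecreasing along the flow. By Lemma \ref{uniq}, these solutions agree with each other and are determined by $\bu_0$. Their final values show that $\bu(e^{\vt'}L,\bX,e^\vt z)$ is holomorphic in $(\vt',\bX,\vt)$, with the required bound. For large $L$, the points $e^{\vt'}L$ cover $\{|s-L|<K\}$. \qed

\section{Linear estimates near the singularity}\label{s6}

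Put $\bar\rho=\sqrt{\bar q}$ and $\bar z=\int_0^\psi\bar\rho^{-1}$. Primes again denote $\p_\psi$. The perturbations of $q$ and $v$ will be governed by
\begin{align*}
\mathbb L_{9/4}f&=f_\tau-\bar\rho f''-\f{\bar z}2f'-\f{\bar q''+2}{2\bar\rho}f+\f{\bar q'}4\int_0^\psi\f f{\bar\rho^3},\\
\mathbb L_{1/4}f&=f_\tau-\bar\rho f''-\Big(\f{\bar z}2+\bar\rho'\Big)f'-\f f{\bar\rho},
\end{align*}
with $f|_{\psi=0}=0$. The index $M\in\{\f94,\f14\}$ is the order of vanishing that we shall impose at $(\tau_*,\psi_*)$.

\subsection{Weighted norms}

We decrease $\nu$ if necessary. Let $\chi(\psi)$ be smooth, positive for $\psi>0$, and constant for large $\psi$. We take it linear with a small slope near $0$, with $\chi(0)=0$, and equal to a large constant near $\psi_*$. Write $f_j=\p_\psi^jf$, and define for real $k$
\[
\|f\|_k^2=\sum_{j\le3}\int_0^\infty(\chi\varrho)^{2j}\varrho^{-2k-1}|f_j|^2e^{2\nu\psi^2}d\psi,\qquad|f|_k=\max_{j\le3}\sup_\psi\,(\chi\varrho)^j\varrho^{-k}|f_j| .
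\]
Clearly $\|af\|_{k+l}\ls|a|_l\|f\|_k$, and $\|f\|_k\ls\|f\|_{k+l}\le\mu^{-l/2}\|f\|_k$ for $l\ge0$. The Cauchy--Schwarz inequality and the Sobolev inequality on intervals of length $\varrho$ give
\begin{equation}\label{sob}
|f|_k\ls\|f\|_{k+1/4}+\|f'\|_{k-5/4},\qquad\Big|\int_0^\psi\f f\varrho\Big|_0\ls\|f\|_{1/4},\qquad|f_j(\psi_*)|\ls\mu^{\f{k-j}2}\|f\|_k\ \ (j\le2).
\end{equation}
We say that $a$ \emph{has order} $l$ if $|a_j|\ls\varrho^{l-j}e^{-3\nu\psi^2/2}$ for all $j$. Then $\|a\|_k\ls1$ for $k<l$, and $\|a\|_k\ls\mu^{(l-k)/2}$ for $k>l$.

By \eqref{ref} and \eqref{sob}, $|\bar z-\psi/c|_0\ls\mu^{-1/8}$. Therefore
\begin{equation}\label{form}
\mathbb L_Mf=f_\tau-\bar\rho f''-\f\psi{2c}f'-a^1f'-a^0f-\mathcal If,\qquad|a^1|_0\ls\mu^{-1/8},\quad|a^0|_{-1}\ls1 .
\end{equation}
The nonlocal term $\mathcal If$ occurs only for $M=\f94$. It is $\bar q'$ times a function whose $|\cdot|_0$ norm is $O(\|f\|_M)$.

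With a small constant $c_1$, the energy, the dissipation and the solution norm are
\begin{gather*}
E=\|f\|_M^2+c_1\|f'\|^2_{M-3/2},\qquad\cD=\|f\|^2_{M+1}+\|f'\|^2_{M-1/2}+\|f''\|^2_{M-2}+\|\psi f'\|^2_{M-3/2},\\
[f]_{M,\lambda}^2=\sup_\tau E+\int_0^{\tau_*}\big(\cD+\lambda^2\mu^{-1}\|f\|_M^2\big)d\tau .
\end{gather*}
From \eqref{sob} we get
\begin{equation}\label{pt}
|f|_{M-1/4}\ls E^{1/2},\qquad|f'|_{M-3/4}\ls\cD^{1/2}.
\end{equation}

\subsection{The energy estimate}

\begin{lemma}\label{en}
Let $\lambda\in\f14\mathbb N$, let $\tau_2$ be close to $\tau_*$, and let $\mathbb L_Mf+\lambda f/\mu=G$ on $[0,\tau_2]$. Suppose that $f_j(\tau_2,\psi_*)=0$ whenever $2\lambda+j<M$. Then on $[0,\tau_2]$, uniformly in $\lambda$ and $\tau_2$,
\[
[f]^2_{M,\lambda}\ls(1+\lambda)E(0)+\int\|G\|^2_{M-1}d\tau .
\]
\end{lemma}

\begin{proof}
We may assume that $f$ is real. Let $m_j$ be the weight of $f_j^2$ in $\|f\|_M^2$. Differentiate the equation $j$ times, multiply by $m_jf_j$, and sum over $j\le3$. Since $\varrho_\tau=-1/(2\varrho)$, we claim that
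\begin{multline}\label{e1}
\f12\f d{d\tau}\|f\|_M^2+\f\lambda\mu\|f\|_M^2+\sum_{j\le3}\f{2j-2M-1}4\int\f{m_j}{\varrho^2}f_j^2+c_0\|f'\|^2_{M-1/2}\\
\le\|G\|_{M-1}\|f\|_{M+1}+C\mu^{-3/4}\|f\|_M^2 .
\end{multline}
The viscous term yields $\int m_j\bar\rho f_{j+1}^2$, and the other terms are handled as follows.
\begin{itemize}
\item The commutators, the term $a^1f'$, and the derivatives of $\varrho,\bar\rho$ in the viscous term contribute $O(\mu^{-1/8}\|f'\|_{M-1/2}\|f\|_{M+1/2})$.
\item The terms $a^0f$ and $\mathcal If$ contribute $O(\mu^{-5/8}\|f\|^2_M)$.
\item The drift $\psi/(2c)$ yields the good term $\f\nu c\int\psi^2m_jf_j^2$, up to $O(\mu^{-1/2}\|f\|_M^2)$. For small $\nu$ it absorbs the error $C\nu^2\int\psi^2m_jf_j^2$ produced by the Gaussian in the viscous term.
\item The derivative of $\chi$ in the viscous term costs $C\int\chi'^2m_{j-1}\bar\rho f_j^2$ for $j\ge1$. Near the wall this is absorbed, as $\chi'$ is small. Elsewhere it is $O(\|f\|_M^2)$.
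\end{itemize}
This proves \eqref{e1}. Next multiply by $-(\varrho^3m_jf_{j+1})'$ instead. The drift and the $\lambda$ term again have the good sign. The commutators and the last three terms of \eqref{form} act as a forcing of size $\mu^{-1/8}(\|f'\|_{M-1}+\|f\|_M)$. Using $\|f'\|^2_{M-1}\le\|f'\|_{M-1/2}\|f'\|_{M-3/2}$, we obtain
\begin{equation}\label{e2}
\f d{d\tau}\|f'\|^2_{M-3/2}+c_0\big(\|f''\|_{M-2}^2+\|\psi f'\|^2_{M-3/2}\big)\ls\|G\|^2_{M-1}+\|f'\|^2_{M-1/2}+\mu^{-1/2}E .
\end{equation}

The coefficients in the sum in \eqref{e1} are at least $1/8$ for $j>M$. For $j<M$, put $Y_j=\mu^{(j-M)/2}f_j(\tau,\psi_*)$. On a fixed interval around $\psi_*$ where $\chi$ is constant, Hardy's inequality gives
\[
\int\varrho^{2j-2M-3}f_j^2\ls\int\varrho^{2j-2M-1}f_{j+1}^2+\mu^{-1}Y_j^2 .
\]
As $\chi$ is large there, the terms with $j<M$ are absorbed by the first term with $j>M$, up to these traces. Adding a small multiple of \eqref{e2} to \eqref{e1}, we get
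\begin{equation}\label{e3}
\dot E+c_0\cD\ls\|G\|^2_{M-1}+\mu^{-3/4}E+\mu^{-1}\sum_{j<M}Y_j^2 .
\end{equation}

To estimate the traces, evaluate the differentiated equation at $\psi_*$. By \eqref{sob} and \eqref{pt},
\[
\Big|\mu\dot Y_j+\Big(\lambda+\f{j-M}2\Big)Y_j\Big|\ls\mu^{1/2}\big(\|G\|_{M-1}+\mu^{1/8}\cD^{1/2}+\mu^{-1/8}E^{1/2}\big).
\]
The coefficient of $Y_j$ has modulus at least $1/8$. If it is positive we integrate forward from a time $\tau_1$. If it is negative we integrate backward from $Y_j(\tau_2)=0$. In both cases
\[
\int_{\tau_1}^{\tau_2}\f{Y_j^2}\mu\ls E(\tau_1)+\int_{\tau_1}^{\tau_2}\big(\|G\|^2_{M-1}+\mu^{1/4}\cD+\mu^{-1/4}E\big).
\]
Fix $\tau_1$ so close to $\tau_*$ that the integrals of $\cD$ and $E$ on the right are absorbed in the integrated form of \eqref{e3}. On $[0,\tau_1]$ use $Y_j^2\ls E$ and Gronwall's lemma. This bounds $\sup E+\int\cD$. Retaining the $\lambda$ term of \eqref{e1} also bounds $\lambda\int\mu^{-1}\|f\|_M^2$, which suffices for bounded $\lambda$. For large $\lambda$, \eqref{e1} alone gives
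\[
\f d{d\tau}\|f\|_M^2+\f\lambda\mu\|f\|_M^2\ls\lambda^{-1}\|G\|^2_{M-1},
\]
and we multiply by $\lambda$ and integrate.
\end{proof}

\subsection{Extraction of the growing and neutral modes}

Let $\chi_*\in C_c^\infty(0,\infty)$ equal $1$ near $\psi_*$. For $M=\f94$ put
\[
e^0=\bar q_\tau,\qquad e^1=\psi\bar q',\qquad e^2=\chi_*(\psi-\psi_*)^2 ,
\]
and for $M=\f14$ put $e^0=\chi_*$. Translating and dilating \eqref{VM} gives
\begin{equation}\label{sym}
\mathbb L_{9/4}e^0=0,\qquad\mathbb L_{9/4}e^1=-2\bar\rho\bar q'' .
\end{equation}
In every case $\|\mathbb L_Me^j\|_{M-1}\ls\mu^{-1/4}$, which lies in $L^2_\tau$. The same bound holds for $\|\mathbb L_{9/4}(\mu\chi_*)+\chi_*\|_{5/4}$.

\begin{lemma}\label{dec}
Let $\lambda\in\f14\mathbb N$ and $\mathbb L_Mf=G$ on $[0,\tau_*)$. There are unique numbers $b_j$, indexed by $2\lambda+j<M$ and linear in $(f(0),G)$, such that
\[
\sum|b_j|^2+\Big[\mu^\lambda\Big(f-\sum b_je^j\Big)\Big]^2_{M,\lambda}\ls(1+\lambda)\tau_*^{2\lambda}E(0)+\int_0^{\tau_*}\|\mu^\lambda G\|_{M-1}^2d\tau ,
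\]
whenever the right side is finite.
\end{lemma}

\begin{proof}
On compact subintervals the equation is uniformly parabolic, so $f$ exists. No nontrivial combination $\mu^\lambda\sum b_je^j$ has finite norm. Indeed, let $j$ be the first index with $b_j\ne0$. For a large $N$ and small $\mu$, we have $|\sum b_ie^i|\gtrsim\mu^{j/2}$ on $N\sqrt\mu\le\psi-\psi_*\le2N\sqrt\mu$. So the integral of its $\cD$ dominates $\int\mu^{2\lambda+j-M-1}d\tau=\infty$. This gives uniqueness.

For $M=\f94$ we have, at $\psi=\psi_*$,
\[
e^0\to-2c,\quad(e^0)'=O(\mu^{-1/8}),\quad e^1=O(\mu^{1/2}),\quad(e^1)'\simeq1,\quad e^2=(e^2)'=0,\quad(e^2)''=2 .
\]
So for either $M$, and $\tau_2$ near $\tau_*$, we can choose $b=b(\tau_2)$ such that $\mu^\lambda(f-\sum b_je^j)$ satisfies the hypotheses of Lemma \ref{en}. Its norm on $[0,\tau_2]$ is $O(1+|b|)$. If $|b|$ were unbounded as $\tau_2\to\tau_*$, dividing by $|b|$ and passing to the limit would contradict the previous paragraph. A subsequence therefore converges, and gives the decomposition. The bound follows from the closed graph theorem for the finitely many $\lambda$ with $2\lambda<M$, and directly from Lemma \ref{en} for the others.
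\end{proof}

\section{Nonlinear stability of the singularity}\label{s7}

In this section we prove Proposition \ref{stab}. As in geometric blow-up for hyperbolic equations \cite{Al}, the position of the singular surface is one of the unknowns.

\subsection{Derivation of the equations}

Given functions $h(s,y)$ and $A(s,y)$, put
\[
\tau=h-x,\qquad\rho=h_s+h_yv-u,\qquad A\psi=\int_0^z\rho,\qquad b=h_s/c,\qquad q=(\rho/b)^2 .
\]
In the variables $(s,y,\tau,z)$, the material derivative is $D=\p_s+v\p_y+\rho\p_\tau+w\p_z$, and $\rho_\tau+v_y+w_z=0$. By \eqref{SS},
\[
(D-\cL)v=0,\qquad(D-\cL)\rho=-h_s+h_{ss}+2vh_{sy}+v^2h_{yy}.
\]
Since $\p_\psi z=A/\rho$, incompressibility in the variables $(s,y,\tau,\psi)$ reads
\[
\p_s(A/\rho)+\p_y(Av/\rho)+\p_\psi(A\,D\psi/\rho)=0 .
\]
Hence, for $\rho>0$, system \eqref{SS} is equivalent to
\begin{equation}\label{sys}
\left\{\begin{aligned}
q_\tau&=A^{-2}\rho q''+Wq'-\rho^{-1}(q_s+vq_y)+S,\\
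v_\tau&=A^{-2}(\rho v')'+Wv'-\rho^{-1}(v_s+vv_y-v),
\end{aligned}\right.
\end{equation}
with $(q,v)=(c^2,0)$ at $\psi=0$ and $\psi=\infty$. Here $\rho=b\sqrt q$, and
\begin{align*}
W&=\int_0^\psi\Big[\f1{2\rho}+\f1A\p_s\Big(\f A\rho\Big)+\f1A\p_y\Big(\f{Av}\rho\Big)\Big],\\
S&=2b^{-2}\big[(b-b_s)(\sqrt q-c)+b_yv(2c-\sqrt q)+h_{yy}v^2\big].
\end{align*}

Let $\beta$ be a small parameter and $\theta'=(\theta_1,\theta_2)=\beta(s-L,y)$. We take
\[
h=cs+X_0+\eta(\theta')-\beta\theta_3,\qquad A=(1+a(\theta'))e^{\beta\theta_4}.
\]
Here $\eta$ and $a$ are unknown polynomials, of degrees at most $4$ and $2$ respectively. The parameters $\theta_3,\theta_4$ serve only to prove analyticity in $\tau$ and $\psi$.

\subsection{Estimates of the nonlinear terms}

We expand all functions in power series $f=\sum f_\alpha\theta^\alpha$ in $\theta\in\bC^4$, and set
\[
\lambda_\alpha=\tfrac14(\alpha_1+\alpha_2)+2(\alpha_3+\alpha_4).
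\]
Each space below is normed by the sum over $\alpha$ of the indicated norm of $\mu^{\lambda_\alpha}f_\alpha$:
\[
\begin{array}{lll}
\mathbb E_M:\ [\,\cdot\,]_{M,\lambda_\alpha},\qquad&\mathbb F_M:\ L^2_\tau(\|\cdot\|_{M-1}),\qquad&\mathbb G_M:\ L^2_\tau(\mu^{-1/4}\|\cdot\|_M),\\[2pt]
\mathbb S^k:\ L^\infty_\tau(|\cdot|_k),&\mathbb W:\ L^2_\tau(|\cdot|_{1/2}).
\end{array}
\]
These series converge for $|\theta_1|,|\theta_2|<\mu^{1/4}$ and $|\theta_3|,|\theta_4|<\mu^2$. Since $\lambda_\alpha$ is additive, the product rules of Section \ref{s6} carry over. By \eqref{sob}, \eqref{pt} and the $\lambda^2$ term in $[\,\cdot\,]_{M,\lambda}$, we have the continuous inclusions
\begin{equation}\label{rules}
\mathbb E_M\subset\mathbb S^{M-1/4},\qquad\nabla_{\theta'}\mathbb E_M\subset\mathbb G_M,\qquad\mathbb S^{-1}\mathbb G_M\subset\mathbb F_M,\qquad\int_0^\psi\mathbb S^{-1}\mathbb G_{1/4}\subset\mathbb W .
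\end{equation}
We write $q=\bar q+p$ and look for
\[
p\in\mathbb E_{9/4}\oplus\bC e^2\oplus\bC\mu\chi_*\subset\mathbb S^2,\qquad v\in\mathbb E_{1/4}\oplus\bC\chi_*\subset\mathbb S^0 .
\]
The explicit summands do not depend on $\theta$.

\begin{lemma}\label{nl}
The right sides of \eqref{sys} are holomorphic functions of $(p,v,\eta,a,\beta)$ near $0$, with values in $(\mathbb F_{9/4}\oplus\bC\chi_*)\times\mathbb F_{1/4}$.
\end{lemma}

\begin{proof}
The quotient $p/\bar q$ is small in the Banach algebra $\mathbb S^0$, so $\rho^k\in\mathbb S^k$ depends holomorphically on the unknowns. It remains to check that the products are bounded. Let $(f,M)$ stand for $(q,\f94)$ or $(v,\f14)$. Counting orders for $\bar q$ and the explicit summands, we have
\begin{equation}\label{have}
\varrho f'',\ \psi f'\in\mathbb F_M,\qquad f'\in L^\infty_\tau(\|\cdot\|_{M-3/2}),\qquad\nabla_{\theta'}f\in\mathbb G_M,\qquad q-c^2,\ v\in\mathbb G_{1/4}.
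\end{equation}
With \eqref{rules}, this handles $\rho f''$ and the terms with the factor $\rho^{-1}$.

\emph{The drift terms.} By \eqref{have}, $\mathbb Wf'\subset\mathbb F_M$. By \eqref{pt}, $\rho'=b^2q'/(2\rho)\in\mathbb W$. We also have $\rho^{-1}-(bc)^{-1}\in\mathbb S^{-1}(q-c^2)$ and $\nabla_{\theta'}q/q\in\mathbb G_{1/4}$. So the integrand of $W$ is a function of $\theta$ plus a sum of elements of $\mathbb S^{-1}\mathbb G_{1/4}$. Thus $W=W_0(\theta)\psi+W_1$ with $W_1\in\mathbb W$, and $Wf'\in\mathbb F_M$.

\emph{The source.} The space $\mathbb F_{9/4}$ contains $\mathbb E_{1/4}$, $\chi_*\sqrt q$, $(1-\chi_*)(\sqrt q-c)$ and all functions of order $1$. It is stable under multiplication by $\mathbb S^0$. Modulo this space, $S=k(\theta)\chi_*$ for a convergent series $k$. Finally $(k(\theta)-k(0))\chi_*\in\mathbb F_{9/4}$, because $\mu^{1/4}\|\chi_*\|_{5/4}\ls\mu^{-3/8}\in L^2_\tau$.
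\end{proof}

\subsection{The fixed point}

\noindent{\bf The data.}
Regard $g=\bu-(F,0)$ as a bounded holomorphic function of $(\theta',X)$ with values in $\sH^1_{\vt_1}$, on $|\theta_i|<3\tau_*^{1/4}$, $|X-X_0|<1$. This corresponds to $K=3\tau_*^{1/4}/\beta$. The surface $\tau=0$ is $X=X_0+\eta-\beta\theta_3$. To pass to the variable $\psi$ on it, write $z=e^\omega\bar z(0,\psi)$ and solve
\begin{equation}\label{inv}
\f1\psi\int_0^{\bar z(0,\psi)}e^\omega\rho(e^\omega z')\,dz'=A .
\end{equation}
When $(\eta,a,\beta,g)=0$, the left side equals $1$ at $\omega=0$, and its derivative there is $\bar z\bar\rho/\psi\simeq1$. So the implicit function theorem applies uniformly in $\psi$. It gives a small $\omega$, holomorphic in all the parameters.

By the mean value property in $\omega$, the data $q-c^2$, $v$ and their first $\psi$-derivatives lie in a Gaussian weighted $L^2$ space. Varying $A$ in \eqref{inv} amounts to dilating $\psi$, so Cauchy's inequalities control their $\psi\p_\psi$-derivatives as well. For small $\nu$, the data therefore have bounded energy $E(0)$ on twice the initial polydisc. Thus they are holomorphic in $(\eta,a,\beta,g)$ for the norm $\sum(1+\lambda_\alpha)\tau_*^{\lambda_\alpha}E_\alpha(0)^{1/2}$, where $E_\alpha$ is the energy of the coefficient of $\theta^\alpha$. At $\beta=0$, $g=0$, the linear part of $(p,v)|_{\tau=0}$ is $(-\eta e^0+ae^1,0)$.

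\medskip\noindent{\bf The linearized problem.}
At the origin, the linearization in $(p,v,\eta,a)$ is
\begin{align*}
\mathbb L_{9/4}p+2a\bar\rho\bar q''&=G+k\chi_*,&(p+\eta e^0-ae^1)|_{\tau=0}&=p^{\rm in},\\
\mathbb L_{1/4}v&=\tilde G,&v|_{\tau=0}&=v^{\rm in},
\end{align*}
with $G\in\mathbb F_{9/4}$, $\tilde G\in\mathbb F_{1/4}$ and $k\in\bC$. By \eqref{sym}, $f=p+\eta e^0-ae^1+k\mu\chi_*$ solves a Cauchy problem for $\mathbb L_{9/4}$, with forcing in $\mathbb F_{9/4}$, that does not involve $\eta$ or $a$. Apply Lemma \ref{dec} to each $f_\alpha$ with $\lambda=\lambda_\alpha$, and choose $\eta_\alpha=b_0$ and $a_\alpha=-b_1$. The condition $2\lambda_\alpha+j<\f94$ selects exactly the monomials allowed in $\eta$ for $j=0$, those allowed in $a$ for $j=1$, and $\alpha=0$ for $j=2$. Lemma \ref{dec} treats $v$ in the same way. So the linearized problem has a bounded solution operator, which preserves real coefficients.

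By Lemma \ref{nl} and the contraction principle, for all small $\beta$ and $g$ there is a small real solution $(p,v,\eta,a)$ of \eqref{sys} with the prescribed data. We fix a small $\beta>0$, and with it $K$ and $\varepsilon_0$. For real $\theta$,
\begin{equation}\label{rho}
\rho\simeq\varrho,\qquad|v|\le1 .
\end{equation}

\subsection{Return to the original variables}

We first note a uniqueness property of \eqref{sys} on compact subintervals of $[0,\tau_*)$. Consider two solutions with the same $h$, $A$ and data. Assume that they are real, with $q$ bounded below, at $\theta'=0$. Assume also that $(q-c^2,v)$ is holomorphic in $\theta'$ with values in $CH^1\cap L^2H^2$, for the weight $e^{\nu\psi^2}$. For $\theta'$ near $0$ the coefficients are nearly real. The weighted $L^2$ estimate for the difference $d$ then gives
\[
\|d(\tau,\theta')\|\le C\int_0^\tau\|\nabla_{\theta'}d(\tau',\theta')\|\,d\tau' .
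\]
Here we used $\|\psi d\|\ls\|d'\|$ and $\|d\|_{L^\infty}\ls\|d'\|$, and the second derivatives of the solutions enter only through an integrable Gronwall factor. Iteration with Cauchy's inequality (Ovsyannikov's argument) gives $d=0$ for small $\tau$ and $\theta'$. Analytic continuation in $\theta'$ and repetition give $d\equiv0$.

Write $f=(q,v)$ for the solution just constructed. By uniqueness, $f$ coincides for small $\tau$ with the given solution on $\mathcal Q$, expressed in the new variables through \eqref{inv}. Hence the identity
\[
f(\tau,\theta',\theta_3,\theta_4,\psi)=f(\tau+\beta\theta_3,\theta',0,0,e^{\beta\theta_4}\psi)
\]
holds at $\tau=0$ for small $\theta_3,\theta_4\ge0$. Both sides solve the same system, so it holds on any compact subinterval, for small enough $\theta_3,\theta_4\geq0$. The left side is holomorphic in $(\theta_3,\theta_4)$. Therefore $f|_{\theta_3=\theta_4=0}$ is holomorphic in $\tau$, in $\theta'$ and under dilations of $\psi$, near each real point with $0<\tau<\tau_*$ and $|\theta_i|<\mu^{1/4}$.

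Set $\theta_3=\theta_4=0$, and invert $z=A\int_0^\psi\rho^{-1}$ as in \eqref{inv}. We obtain a field $\bu$ that solves \eqref{SS} and is locally holomorphic in $(s,x,y)$ with values in a Gaussian weighted $H^1$. The equation supplies two more $z$-derivatives. Thus $\bu$ is a bounded solution on
\[
\cO=\{\tau>0,\ \Phi<\tau_*\},\qquad\Phi=\tau+2|\theta'|^4 .
\]
On $\cO$ we have $|\theta'|\le\mu^{1/4}$. So for small $\beta$, \eqref{rho} gives
\[
D\Phi=\rho+8\beta|\theta'|^2(\theta_1+v\theta_2)\ge c_0\mu^{1/2}-C\beta\mu^{3/4}>0 .
\]
For small $\tau$, $\bu$ equals the given solution, which is determined by the datum. Lemma \ref{uniq}, applied to each level $\{\Phi<\tau_1\}$ with $\tau_1<\tau_*$, shows that $\bu$ is determined by the datum on all of $\cO$.

Finally take $\theta'=0$ and $x_*=h(L,0)-\tau_*$, so that $\mu=x-x_*$. By \eqref{rho},
\[
h_s-\max_z(u-h_yv)=\min_\psi\rho\simeq\sqrt{x-x_*}.
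\]
In the original variables this is \eqref{sing}, and Proposition \ref{stab} is proved. \qed

\appendix
\section{Proof of Lemma \ref{uniq}}

We localize the cancellation of \cite{DG,LMY}. Let $f=\bu^1-\bu^2$, $\omega=w^1-w^2$ and $\cP=\p_t+\bu^2\cdot\nabla+w^1\p_z-\p_z^2$. Then
\[
\cP f=-f\cdot\nabla\bu^1-\omega\bu^2_z .
\]
Multiply $f$ and $\omega$ by a Gevrey-2 cut-off in $(t,x,y)$ that equals $1$ near the compact set in the statement. They are unchanged on $\{\Phi<a\}$. Multiply the coefficients by a second cut-off, supported in $\cO$ and equal to $1$ near the support of the first. It suffices to show that if $f$ vanishes on $\{\Phi<a\}$ at time $t_0$, then it does so for a further time independent of $t_0$.

Let $\ell=\ell_0e^{-\Lambda(t-t_0)}$, with $\ell_0$ small and $t-t_0\le1/\Lambda$. Set
\[
\|f\|_{(k)}^2=\sum_\alpha(1+|\alpha|)^{2k}\Big(\f{\ell^{|\alpha|}}{\alpha!\,|\alpha|!}\Big)^2\int(a-\Phi)_+e^{-z}|\p_h^\alpha f|^2\,dx\,dy\,dz .
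\]
In the Leibniz formula, $\alpha'$ derivatives on a Gevrey-2 coefficient contribute a factor $C(C\ell)^{|\alpha'|}\binom{|\alpha|}{|\alpha'|}^{-1}$. So such coefficients are bounded multipliers. The commutator with $\bu^2\cdot\nabla$ costs one factor $1+|\alpha|$, and the commutator with $w^1\p_z$ is bounded in terms of $f_z$. Moreover $\|\nabla f\|_{(k)}\ls\|f\|_{(k+2)}$, and the weight $(a-\Phi)_+$ decreases along $\p_t+\bu^2\cdot\nabla$. Hence, for large $\Lambda$ and under Dirichlet or Neumann conditions,
\begin{equation}\label{gev}
\f d{dt}\|f\|_{(k)}^2+\Lambda\|f\|^2_{(k+1/2)}+\|f_z\|^2_{(k)}\le2\|\cP f\|_{(k-1/2)}\|f\|_{(k+1/2)} .
\end{equation}

Solve the linear problem $\cP\cH=\omega$ with $\cH=0$ at $t=t_0$ and at $z=0$. For a short time, $\cH$ is supported where the second cut-off equals $1$. By \eqref{gev} without the weight $(a-\Phi)_+$, both $\cH$ and $\cH_z$ are Gevrey-2, and we decrease $\ell_0$ so that all norms below are finite. With $g=f+\bu_z^2\cH$, we have on $\{\Phi<a\}$
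\begin{align*}
\cP g&=-(g-\bu^2_z\cH)\cdot\nabla\bu^1+(\cP\bu_z^2)\cH-2\bu^2_{zz}\cH_z,&g|_{z=0}&=0,\\
\cP\cH_z&=-\dv g+(\dv\bu^2_z)\cH+(\dv\bu^1)\cH_z,&\cH_{zz}|_{z=0}&=0 .
\end{align*}
The coefficient $\cP\bu^2_z=\omega\bu^2_{zz}-\bu^2_z\cdot\nabla\bu^2+(\dv\bu^2)\bu^2_z$ is Gevrey-2 uniformly in $z$, like all the others. Hardy's inequality gives $\|\cH\|_{(k)}\le2\|\cH_z\|_{(k)}$. Applying \eqref{gev} to $g$ with $k=1$ and to $\cH_z$ with $k=0$, we find
\[
\f d{dt}\big(\|g\|^2_{(1)}+\|\cH_z\|_{(0)}^2\big)+(\Lambda-C)\big(\|g\|^2_{(3/2)}+\|\cH_z\|^2_{(1/2)}\big)\le0 .
\]
For $\Lambda\ge C$, this forces $g=0$ and $\cH=0$ on $\{\Phi<a\}$, and hence $f=0$ there. \qed

\begin{thebibliography}{99}\small
\bibitem{Al} S. Alinhac, \emph{Blowup for nonlinear hyperbolic equations}, Birkh\"auser, 1995.
\bibitem{An} S. Angenent, Nonlinear analytic semiflows, Proc. Roy. Soc. Edinburgh A 115 (1990).
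\bibitem{CGIM} C. Collot, T.-E. Ghoul, S. Ibrahim, N. Masmoudi, On singularity formation for the two dimensional unsteady Prandtl system around the axis, arXiv:1808.05967.
\bibitem{CGM} C. Collot, T.-E. Ghoul, N. Masmoudi, Singularities and unsteady separation for the inviscid two-dimensional Prandtl's system, arXiv:1903.08244.
\bibitem{CHT} S. J. Cowley, L. M. Hocking, O. R. Tutty, The stability of solutions of the classical unsteady boundary-layer equation, Phys. Fluids 28 (1985).
\bibitem{DK} F. De Anna, J. Kortum, Linear instability of the Prandtl equations via hypergeometric functions and the harmonic oscillator, arXiv:2503.02417.
\bibitem{DG} H. Dietert, D. G\'erard-Varet, Well-posedness of the Prandtl equations without any structural assumption, Ann. PDE 5 (2019).
\bibitem{EE} W. E, B. Engquist, Blowup of solutions of the unsteady Prandtl's equation, Comm. Pure Appl. Math. 50 (1997).
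\bibitem{ESC} J. W. Elliott, F. T. Smith, S. J. Cowley, Breakdown of boundary layers: (i) on moving surfaces; (ii) in semi-similar unsteady flow; (iii) in fully unsteady flow, Geophys. Astrophys. Fluid Dyn. 25 (1983).
\bibitem{GD} D. G\'erard-Varet, E. Dormy, On the ill-posedness of the Prandtl equation, J. Amer. Math. Soc. 23 (2010).
\bibitem{IV} M. Ignatova, V. Vicol, Almost global existence for the Prandtl boundary layer equations, Arch. Ration. Mech. Anal. 220 (2016).
\bibitem{Ka} S. Kaplan, On the growth of solutions of quasi-linear parabolic equations, Comm. Pure Appl. Math. 16 (1963).
\bibitem{KVW} I. Kukavica, V. Vicol, F. Wang, The van Dommelen and Shen singularity in the Prandtl equations, Adv. Math. 307 (2017).
\bibitem{LMY} W.-X. Li, N. Masmoudi, T. Yang, Well-posedness in Gevrey function space for 3D Prandtl equations without structural assumption, Comm. Pure Appl. Math. 75 (2022).
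\bibitem{Li} G. M. Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.
\bibitem{LZ} X. Lin, T. Zhang, Almost global existence for the 3D Prandtl boundary layer equations, Acta Appl. Math. 169 (2020).
\bibitem{LCS} M. C. Lombardo, M. Cannone, M. Sammartino, Well-posedness of the boundary layer equations, SIAM J. Math. Anal. 35 (2003).
\bibitem{OS} O. A. Oleinik, V. N. Samokhin, \emph{Mathematical models in boundary layer theory}, Chapman \& Hall/CRC, 1999.
\bibitem{PZ} M. Paicu, P. Zhang, Global existence and the decay of solutions to the Prandtl system with small analytic data, Arch. Ration. Mech. Anal. 241 (2021).
\bibitem{PX1} X. Pan, C.-J. Xu, Global tangentially analytical solutions of the 3D axially symmetric Prandtl equations, arXiv:2202.05969.
\bibitem{PX} X. Pan, C.-J. Xu, Long-time existence of Gevrey-2 solutions to the 3D Prandtl boundary layer equations, arXiv:2212.02113.
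\bibitem{SC} M. Sammartino, R. E. Caflisch, Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space I, Comm. Math. Phys. 192 (1998).
\bibitem{VS} L. L. van Dommelen, S. F. Shen, The spontaneous generation of the singularity in a separating laminar boundary layer, J. Comput. Phys. 38 (1980).
\bibitem{WWZ} C. Wang, Y. Wang, P. Zhang, On the global small solution of 2-D Prandtl system with initial data in the optimal Gevrey class, arXiv:2103.00681.
\bibitem{XZ} Z. Xin, L. Zhang, On the global existence of solutions to the Prandtl's system, Adv. Math. 181 (2004).
\end{thebibliography}
\end{document}
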